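\documentclass[letterpaper,11pt]{article}

\title{The Dimension of Naive Bayes Models with Three Features}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\case}[1]{\vskip .2cm \noindent {\sl #1}\ }

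\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the dimension of every naive Bayes model with three features
which has fewer parameters than the saturated model. For tables with more than
$15000$ entries we determine it for any number of classes, and we obtain the
generic rank. The defective cases are the ones conjectured by Abo, Ottaviani
and Peterson. The proof uses vector bundles on an elliptic curve.
\end{abstract}

\section{Introduction}

The {\em naive Bayes model} is the Bayesian network in which one hidden
variable is the only parent of each observed variable. Suppose that the hidden
variable has $r$ classes, and that there are three observed features with
$a\leq b\leq c$ levels. Garcia, Stillman and Sturmfels \cite[\S 7]{GSS}
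identified the Zariski closure of this model with the secant variety
$\Sec^r(X)$ of the Segre variety
$$ X \quad=\quad \pp^{a-1}\times\pp^{b-1}\times\pp^{c-1}
\quad\subset\quad \pp^{abc-1}. $$
Its points are the tensors of border rank at most $r$. By counting parameters,
\begin{equation}\label{expdim}
\dim \Sec^r(X) \quad\leq\quad \min\{\,r(a+b+c-2),\ abc\,\}-1 .
\end{equation}
The model is {\em defective} if this inequality is strict. The problem of
listing the defective models is raised in \cite{GSS}. It decides when the
parameters of the model are locally identifiable, and it contains the problem of
finding the rank of a generic tensor. Abo, Ottaviani and Peterson \cite{AOP}
conjectured a complete list; see also Friedland \cite{Fri}. Our main result
confirms their list for three features.

\begin{thm}\label{main}
Let $2\leq a\leq b\leq c$, and suppose that $\,r(a+b+c-2)<abc\,$ or that
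$\,abc>15000$. Then equality holds in \eqref{expdim}, except in the following
cases:
\begin{itemize}
\item[(i)] $ab-a-b+2<r<\min(c,ab)$, with dimension $r(ab+c-r)-1$;
\item[(ii)] $(a,b,c)=(3,n,n)$, $n$ odd, $r=(3n-1)/2$, where $\Sec^r(X)$ is a
hypersurface;
\item[(iii)] $(a,b,c)=(3,4,4)$ and $r=5$, with dimension $43$.
\end{itemize}
\end{thm}

\begin{cor}\label{maincor}
Let $\,2\leq a\leq b\leq c\leq (a-1)(b-1)+1\,$ and $\,r_0=abc/(a+b+c-2)$.
\begin{itemize}
\item[(a)] For every $r\leq r_0-1$, a general tensor of rank $r$ is a sum of $r$
tensors of rank one in only one way.
\item[(b)] If $abc>15000$ then the generic rank is $\lceil r_0\rceil$, except for
the formats $(3,n,n)$ with $n$ odd, where it is $\lceil r_0\rceil+1$.
\end{itemize}
\end{cor}

The three exceptions are known. The unbalanced case (i) appears in \cite{CGG}
and \cite{AOP}, case (ii) is due to Strassen \cite{Str}, and case (iii) is
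computed in \cite{AOP}. Strassen also found the generic rank asymptotically, and
exactly under divisibility conditions. Lickteig \cite{Lic} settled the cubical
formats. The conjecture is proved for $r\leq 6$ in \cite{AOP}, and it was tested
numerically in \cite{Fri} and \cite{VVM}. The general bounds in \cite{Str},
\cite{BCO} and \cite{BC} all leave open a window of ranks around $r_0$.

For small tables we rely on a computation over a finite field by Chiantini,
Ottaviani and Vannieuwenhoven \cite[Theorem 1.1]{COV}. They prove that a general
tensor of rank $r<r_0$ has a unique decomposition if $abc\leq 15000$, apart from
unbalanced formats, case (iii), and the two non-defective cases $(4,4,4;6)$ and
$(3,6,6;8)$. Our contribution is the proof for all $abc>15000$, and it needs no
computer. We do not treat the ranks $r\geq r_0$ in the finitely many formats
with $abc\leq 15000$, nor models with more than three features.

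This paper is organized as follows. In Section 2 we recall the classical method
of splitting one factor into blocks \cite{Str}, \cite{AOP}, which is exact only
when certain numbers divide each other. Our idea is to treat the remaining blocks
by semistability on an elliptic curve, where no divisibility is needed. The tools
are collected in Section 3. In Section 4 we move the points towards an elliptic
curve. This turns most of the tangency conditions into the definition of a map
between two vector bundles. The other conditions are handled by dimension counts,
in the spirit of Hochster and Laksov \cite{HL} and Schofield \cite{Sch}. This is
done in Section 5 for $a=3$ and in Section 6 for $a\geq4$. In Section 7 we choose
the numerical parameters and complete the proof.

\section{Tangent Spaces and Blocks}

We work over $\cc$. Put $S=\pp^{a-1}\times\pp^{b-1}$ and
$$ m\,=\,\dim S\,=\,a+b-2, \qquad e\,=\,ab-r . $$
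We may assume $e\geq0$. The bilinear forms which vanish at $r$ general points
$y_1,\dots,y_r\in S$ make up a space $Q$ of dimension $e$. For $s\leq r$ and
general vectors $z_1,\dots,z_s\in\cc^k$ we define
$$ K(k,s)\quad=\quad\bigl\{\,\varphi\in\Hom(\cc^k,Q)\ :\ \varphi(z_i)
\hbox{ is singular at } y_i \hbox{ for } i\leq s\,\bigr\}. $$
We call $(k,s)$ a {\em block}. It is {\em subabundant} if $ke\geq sm$,
{\em superabundant} if $ke\leq sm$, and {\em good} if
$\dim K(k,s)=\max(0,ke-sm)$. By Terracini's Lemma, $\dim K(c,r)$ is the
codimension of $\Sec^r(X)$. So equality holds in \eqref{expdim} if and only if
$(c,r)$ is good.

\begin{lem}\label{split}
(a) If two good blocks with the same $e$ are both subabundant or both
superabundant, then their sum is good.

(b) A good subabundant block stays good when $s$ decreases or $e$ increases. A
good superabundant block stays good when $s$ increases.

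(c) The block $(1,1)$ is good, and $(1,2)$ is good if $e\leq 2m-2$.
\end{lem}

\begin{proof}
For (a), specialize the $z_i$ into two complementary subspaces. Part (b) is clear.
For (c), two affine tangent spaces of $S$ span a space of dimension $2m$, and
general points impose independent conditions on any linear system.
\end{proof}

If $e\leq m$ then $K(1,1)=0$, so $\dim K(c,r)=e\cdot\max(0,c-r)$. If $e\geq m$
and $r\leq c$ then $(c,r)$ is good by Lemma \ref{split}. This proves Theorem
\ref{main} for $c\geq ab-m$, and it produces case (i). In view of \cite{COV},
we assume from now on that
$$ abc>15000,\qquad 3\leq a,\qquad c<ab-m,\qquad
r\in\{\lfloor r_0\rfloor,\lceil r_0\rceil\},\qquad e>m. $$
These two values of $r$ suffice, and in case (ii) the next secant variety after
the hypersurface fills the space.

A block is {\em normalized} if $s>k$ and either $e=\lceil sm/k\rceil$ or
$s=\lceil ke/m\rceil$. It is {\em long} if $k=m+1$, $e=hm\pm1$ and $s=hk\pm1$,
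with equal signs and $h\geq2$.

\begin{prop}\label{reduce}
It suffices to prove that the normalized blocks are good, where $e$ is at most
its original value, $k\leq c$, and either $2\leq k\leq m$ or the block is long.
If $c\leq m$ then only $k=c$ is needed.
\end{prop}

\begin{proof}
By Lemma \ref{split} we can split off blocks $(m,e)$ until $k\leq m$. If $k=1$
and $e\leq2m-2$ then we use part (c). If $k=1$ and $e\geq 2m-1$ then we stop one
step earlier, at $k=m+1$. Unless this block is long, it splits into two blocks on
the same side, the first of which has $2\leq k_1\leq m-1$ and
$|k_1e-s_1m|\leq1$. Finally, we normalize by lowering $e$ in a subabundant block,
and by lowering $s$ in a superabundant block.
\end{proof}

\section{Vector Bundles on an Elliptic Curve}

Let $E$ be an elliptic curve. We use the following standard facts \cite{Ati}. The
Euler form $\chi(\cF,\cF')=\rk\cF\cdot\deg\cF'-\deg\cF\cdot\rk\cF'$ is skew, and
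$\Ext^1(\cF,\cF')$ is dual to $\Hom(\cF',\cF)$. Every bundle is the direct sum of
its Harder--Narasimhan factors, whose slopes we call its {\em slopes}. The stack
of bundles with given rank and determinant is irreducible, and its general member
is semistable. Stable bundles have coprime rank and degree, and they are determined
by rank and determinant. A {\em modification} of $\cW$ at $r$ distinct points is
the kernel of a surjection from $\cW$ onto the structure sheaf of these points.

\begin{lem}\label{modify}
Let $\cW$ have rank $w$, degree $e+r$ with $r>0$, and Harder--Narasimhan factors
of ranks $w_i$ and slopes $\mu_i\geq\mu:=e/w$. Suppose that each stable
constituent $\cS$ of slope $\mu(\cS)>\mu$ has multiplicity at most
\begin{equation}\label{mult}
\rk\cS\cdot\textstyle\sum_i w_i\bigl(\min(\mu_i,\mu(\cS))-\mu\bigr).
\end{equation}
Then a general modification $\cV$ at $r$ general points is semistable. If all
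$\mu_i>\mu$ then $\cV$ is a general bundle. The hypothesis on $\cS$ holds if
its multiplicity is one, or if $\mu(\cS)\geq\mu+1$.
\end{lem}

\begin{proof}
An unstable $\cV$ has a stable subbundle $\cS$ of slope $>\mu$. The map
$\cS\to\cW$ has corank at most one at every point. For a fixed such map, the
modifications which contain its image have codimension at least $r\cdot\rk\cS$.
The dimension of $\Hom(\cS,\cW)$ is at most $r\cdot\rk\cS$, minus the positive
integer \eqref{mult}, plus the multiplicity of $\cS$. The bundle $\cS$ moves in a
one-dimensional family, and only finitely many $\cS$ are constituents of $\cW$.
Hence the maps $\cS\to\cW$, up to scalars, depend on fewer than $r\cdot\rk\cS$
parameters, and a general $\cV$ is semistable. If all $\mu_i>\mu$ then
$\Ext^1(\cV,\cW)=0$, so every deformation of $\cV$ is a subsheaf of $\cW$.
\end{proof}

Given distinct points $p_1,\dots,p_t\in E$ and subspaces $C_i\subset\cc^k$ of
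dimensions $j_i$, let
\begin{equation}\label{defG}
\cG\quad=\quad \cc^k\otimes\cO\,+\,\textstyle\sum_i C_i\otimes\cO(p_i),
\qquad \iota_i:\ C_i\otimes\cO(p_i)\hookrightarrow\cG .
\end{equation}
This bundle has rank $k$ and degree $\sum j_i$. We call $(k;j_1,\dots,j_t)$ a
{\em Schur vector} if only scalar matrices preserve $t$ general subspaces of these
dimensions.

\begin{lem}\label{schur}
(a) The vector $(k;j_1,\dots,j_t)$ is a Schur vector if $t>k$ and all $j_i=1$, or
if the $j_i$ differ by at most one and $\sum j_i(k-j_i)>k^2$.

(b) For a Schur vector and general $C_i$, the bundle $\cG$ is general among
bundles with its rank and determinant.

(c) If $(k-j_1;j_2,\dots,j_t)$ is a Schur vector as well, then $\iota_1$ is a
general map to $\cG$, and its cokernel is general among bundles with its rank and
determinant.
\end{lem}

\begin{proof}
(a) The first case is clear. In the second, the Tits form
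$k^2-\sum j_i(k-j_i)$ of the star quiver is negative. The reflection
$k\mapsto\sum j_i-k$ and the duality which replaces every $j_i$ by $k-j_i$
preserve the hypothesis and the conclusion, and the hypothesis forces all entries
to stay non-negative. So we may assume $2k\leq\sum j_i\leq tk/2$. After reflecting
at the entries equal to $(k+1)/2$, we are in the fundamental region, unless
$(k,t)=(3,5)$. Vectors with negative Tits form in that region are Schur roots for
every orientation \cite{Kac}. For $(k,t)=(3,5)$, the configuration contains four
general points, or three general points and a general line, in $\pp^2$.

(b) An endomorphism of $\cG$ is orthogonal to the image of
$\bigoplus\Hom(C_i,\cc^k/C_i)$ in $\Ext^1(\cG,\cG)$ if and only if it preserves
$\cc^k\otimes\cO$. It is then a constant matrix which preserves all $C_i$, hence a
scalar. So moving the $C_i$ gives all deformations with fixed determinant.

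(c) The cokernel is the bundle \eqref{defG} for $\cc^k/C_1$, so (b) applies to it.
By varying the lifts of the subspaces from $\cc^k/C_1$ to $\cc^k$ we obtain all
extension classes, because $H^1(\cO(p_1))=0$.
\end{proof}

We say that $(\cF,\cF')$ is a {\em general pair} if it is general among pairs of
bundles with the same ranks and determinants, and if $(\det\cF,\det\cF')$ is a
general point of an irreducible variety on which
$\det\cF\otimes(\det\cF')^{-1}$ is not constant.

\begin{lem}\label{count}
Let $(\cF,\cF')$ be a general pair. Consider non-zero maps $\cF\to\cF'$ together
with filtrations of the kernel and of the cokernel. With the image, these give
filtrations of $\cF$ and of $\cF'$. Fix the ranks and degrees of all graded pieces.
Then these data form a variety of dimension at most $\sum\chi(\cS,\cS')$, where
the sum is over all pairs of pieces of $\cF$, or of $\cF'$, with $\cS$ preceding
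$\cS'$. If pieces other than the image are required to be isomorphic to given
bundles $\cS$, then the bound drops by $\sum\dim\End(\cS)$.
\end{lem}

\begin{proof}
The stack of coherent sheaves of given rank and degree has dimension zero, and the
point $\cS$ has dimension $-\dim\End(\cS)$. The stack of extensions of $\cS'$ by
$\cS$ has relative dimension $\chi(\cS,\cS')$. So the stack of all our data, with
$\cF$ and $\cF'$ varying, has the stated dimension. Twisting the image by
$\Pic^0(E)$ moves the pair of determinants along the diagonal. Hence restricting
the determinants to the given variety lowers the dimension by the codimension of
that variety, just as it does for the stack of pairs. Now take the fiber over a
general pair.
\end{proof}

In particular, a general pair with equal slopes admits no non-zero map. Thus
$\dim\Hom(\cF,\cF')=\max(0,\chi(\cF,\cF'))$ for every general pair.

\section{Degeneration to an Elliptic Scroll}

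Let $L_A$ and $L_B$ be very ample line bundles on $E$ of degrees at most $a$ and
$b$. Their complete linear systems embed $E$ as a curve $D\subset S$, with
conormal bundle $N^*$. Put $L_1=L_A\otimes L_B$. Let $W$ be a space of bilinear
forms which maps onto $H^0(L_1)$, with kernel $I$. Suppose that $\cU$ is a quotient
bundle of $N^*\otimes L_1$ such that taking differentials gives an isomorphism
$I\simeq H^0(\cU)$. We set $\cW=L_1\oplus\cU$, and we identify $W$ with $H^0(\cW)$
by choosing a complement to $I$.

Take local coordinates $(p,x,\eta)$ on $S$ such that $D=\{x=\eta=0\}$ and the
$x$-directions are dual to $\cU$. We move the points to
$y_i=(p_i,\varepsilon x_i,0)$, and we write a form as $f_0+\varepsilon^{-1}f_1$
with $f_1\in I$. For $\varepsilon\to0$, its value at $(p,\varepsilon x,0)$ tends to
$$ f_0(p)\,+\,\langle x,f_1(p)\rangle, $$
together with the derivatives in $p$ and $x$. So, in the limit, the forms through
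all $y_i$ become the sections of a general modification $\cV$ of $\cW$. The
vanishing of the $p$- and $x$-derivatives at $y_i$ means that the section vanishes
in the fiber of $\cV$ at $p_i$. Therefore $\varphi$ becomes a map
$$ \varphi\ :\ \cG\longrightarrow\cV, $$
where $\cG$ is the bundle \eqref{defG} for the lines $\cc z_1,\dots,\cc z_s$. The
remaining conditions are that the $\eta$-derivatives of the part $f_1$ of
$\varphi(z_i)$ vanish at $p_i$. By semicontinuity, the dimension of the space of
such maps is an upper bound for $\dim K(k,s)$.

We begin with two curves for which there are no $\eta$-directions.

\begin{prop}\label{local}
Normalized blocks with $k\leq m$ are good if $a\geq4$ and $e\leq 8m/5$, and also if
$a=3$ and $e\leq 11m/10$.
\end{prop}

\begin{proof}
Take general $L_A,L_B$ of degrees $(4,4)$ if $a\geq 4$, and $(3,6)$ if $a=3$. Let
$\cU_0$ be the conormal bundle of $D$ in $\pp^3\times\pp^3$ or
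$\pp^2\times\pp^5$, twisted by $L_1$. Its rank and degree are $(5,8)$ or $(6,9)$.
It is an extension of the stable bundle $\Omega(1)|_E\otimes L_A$ of positive degree,
which comes from the second factor, by $(L_B\otimes L_A^{-1})^{\oplus2}$ or by
$L_B\otimes L_A^{-2}$. Hence $H^1(\cU_0)=0$.

The forms which are singular at the points of a reduced divisor $\Delta\subset D$
make up $H^0(L_A(-\Delta))\otimes H^0(L_B(-\Delta))$. For $\deg\Delta=3$ this space
injects into $H^0(L_1)$. By comparing dimensions, the forms vanishing on $D$
map isomorphically onto $H^0(\cU_0)$. For $\deg\Delta=1$ the space maps onto
$H^0(L_1(-2\Delta))$, so $\cU_0$ is globally generated. Thus all its slopes exceed
$1$, and they are at least $6/5$.

In the case $(4,4)$, the bundle $\cU_0$ is stable. Indeed, it is invariant under
translation by $4$-torsion points, so its Harder--Narasimhan factors have degrees
divisible by $4$. If it were unstable then it would have a factor of rank two and
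degree four. Some non-zero form vanishing on $D$ would then be singular at two
points of $D$. But the above space injects into $H^0(L_1)$ also for
$\deg\Delta=2$, because $L_A\not\simeq L_B$.

For $a\geq4$, we place $(a-4)(b-4)$ of the points $y_i$ with $i>s$ at the
coordinate points of the opposite face $\pp^{a-5}\times\pp^{b-5}$, and we let $W$
be the space of forms through them. This leaves $r'=4m-8-e$ points. Our
standing assumptions give $m>10$, so $r'>e\geq s$. The construction above applies
with $\cU=N^*\otimes L_1=\cU_0\oplus L_B^{\oplus (a-4)}\oplus L_A^{\oplus (b-4)}$.
For $a=3$ we take all forms, $r'=r$ and $\cU=\cU_0\oplus L_A^{\oplus (b-6)}$; here
$m\geq52$, so \eqref{mult} exceeds $5$. In both cases $\cV$ is semistable of rank
$m$ and degree $e$, by Lemma \ref{modify}, and $\cG$ is semistable by Lemma
\ref{schur}. This proves the claim if $ke\neq sm$.

If $ke=sm$ then we may assume that $k$ and $s$ are coprime. A non-zero map would
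make $\cG$ a stable constituent of $\cV$. By symmetry, $\cV$ would have a
constituent with determinant $\cO(\sum_{i\in\Sigma}p_i)$ for every $s$-subset
$\Sigma$ of the $r'$ points. There are more than $m$ such subsets, which is impossible.
\end{proof}

For all other blocks we need $\eta$-directions. We shall separate the conditions
they give from the bundle $\cV$ by letting the points collide in $t$
{\em clusters}. Fix $1\leq u\leq a-2$, a line bundle $L=L_A$ of degree $u+2$, and
put $w=m-u$.

\begin{prop}\label{model}
Let $\,2\leq t\leq b-3\,$ and $\,e/w<u+1-1/(b-t-1)$. Let $j_1+\dots+j_t=s$ with
$1\leq j_i\leq k$, and define $\cG$ by \eqref{defG} with general $p_i$ and $C_i$. Then
\begin{equation}\label{bound}
\dim K(k,s)\ \leq\ \dim\bigl\{\,\varphi\in\Hom(\cG,\cV)\ :\
\beta_i\circ\varphi\circ\iota_i=0\ \hbox{ for } i\leq t\,\bigr\}.
\end{equation}
Here $\cV$ is general among bundles of rank $w$ and degree $e$ whose determinant
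is a fixed line bundle twisted by $-\sum j_ip_i$. The maps
$\beta_i:\cV\to L(-p_i)$ are general, and together they are surjective.
\end{prop}

\begin{proof}
Take $L_B$ of degree $b$, and let $W$ consist of all forms. The kernel $\cB$ of
$H^0(L_B)\otimes\cO\to L_B$ is stable of slope $-b/(b-1)$; see \cite{EL}. We take
$$ \cU\quad=\quad(\cB\otimes L)\,\oplus\,L_B^{\oplus (a-u-2)}. $$
The $\eta$-directions are the $u$ normal directions of $E$ in its span
$\pp^{u+1}$. Evaluating the second argument of a form at the point $p\in E$ gives
a map $\beta_p:\cV\to\cB\otimes L\to L(-p)$. In the presence of the other
conditions, the $\eta$-conditions say that the section
$\beta_{p_i}(\varphi(z_i))$ is zero.

Now let $j_i$ of the first $s$ points tend to the same point $p_i$ of $E$. Their
vectors $z$ stay fixed and span $C_i$, and their coordinates $x$ are the values of
one local section of $\cU^*\otimes L_1$. The bundles $\cG$ and $\cV$ vary in flat
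families, and the $\eta$-conditions tend to $\beta_{p_i}\varphi\,\iota_i=0$. Let
$T$ be the limit divisor of all $r$ points. The limit of $\cV$ is an extension
\begin{equation}\label{ext}
0\to L_1(-T)\to\cV\to\cU\to0,
\end{equation}
whose class is the image of $x\in H^0(\cU^*\otimes L_1|_T)$. Every class occurs,
since $H^1(\cU^*\otimes L_1)=0$. The line bundle $\cO(T)$ is general, and general
modifications of $\cW$ are among the extensions \eqref{ext}. So Lemma
\ref{modify} shows that we obtain a general $\cV$ with a general surjection onto
$\cU$.

The map $\cB\to\bigoplus\cO(-p_i)$ is surjective, and its kernel is the analogue of
$\cB$ for $L_B(-\sum p_i)$. Hence the kernel $\cU_1$ of $\cU\to\bigoplus L(-p_i)$
has no slopes other than $b$ and $u+1-1/(b-t-1)$. These exceed $e/w$, so
$\Ext^1(\cV,\cU_1)=0$. Thus a general map $\cV\to\cU$ induces general maps
$\beta_i=\beta_{p_i}$.
\end{proof}

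\section{Models with a Ternary Feature}

In this section $a=3$. We have $b\geq51$, $u=1$ and $w=b=m-1$. The space
$\Hom(\cO(p),L(-p))$ is one-dimensional. The non-split extension $\cE$ of $L(-p)$
by $\cO(p)$ is the stable bundle of rank two with determinant $L$, so it does not
depend on $p$. By duality, a map $\cO(p)\to\cV$ is killed by all
$\beta:\cV\to L(-p)$ if and only if it extends to $\cE$. This bundle of slope
$3/2$ is responsible for the exceptions (ii) and (iii).

\begin{prop}\label{ternary}
Theorem \ref{main} holds for $a=3$.
\end{prop}

\begin{proof}
We distinguish three cases.

\case{The case $r>3b/2$.}
Then $e/w<3/2$. By Propositions \ref{reduce} and \ref{local}, we consider a
normalized block with $k\leq m$ and $e>11m/10$. We use $t=\min(s,b-3)$ clusters of
sizes one and two. If size two occurs then $s-k\geq4$ and $k>4$, so
$\sum j_i^2\leq 2s<k(s-k)$. By Lemma \ref{schur}, $(\cG,\cV)$ is a general pair.
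Put $h=\chi(\cG,\cV)=ke-sm+s$.

For $0\neq\varphi\in\Hom(\cG,\cV)$, let $C_0$ be the kernel of
$\cc^k\to H^0(\cV)$. The subbundle $\cK_0\subset\cG$ which it generates has rank
$l_0=\dim C_0$ and degree $d_0=\sum\dim(C_0\cap C_i)$. Since $\Hom(\cE,\cV)=0$, the
equations in \eqref{bound} impose exactly $s-d_0$ linear conditions on the
$\beta_i$. It is therefore enough to show that the maps $\varphi$ with given
$d_0>0$ form a set of dimension at most $\max(h,s)-d_0$.

Let $\cK=\ker\varphi$ have rank $l\geq l_0$ and degree $d\leq ls/k$. By Lemma
\ref{count}, the dimension is at most
$$ h-\chi(\cK,{\rm coker}\,\varphi)\ =\ h-l(e-s)+d(m-k)-d\ \leq\
h-\tfrac lk(h-s)-d\ \leq\ \max(h,s)-d. $$
This suffices if $d\geq d_0$. Otherwise we include $\cK_0$ in the filtration, which
adds $\chi(\cK_0,\cK)=l_0d-ld_0\leq d-d_0$ to the bound.

\case{The case $r\leq 3b/2$, in general.}
We exchange the roles of $b$ and $c$, so that $m=c+1$ and $e=3c-r$. The block
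$(2,3)$ is then good. Indeed, three general tangent spaces fill
$\cc^3\otimes\cc^3\otimes\cc^2$, and the quotient of
$\cc^3\otimes\cc^c\otimes\cc^2$ by three general tangent spaces is
$\cc^{c-3}\otimes\cc^3$. Each further point contributes a general vector tensored
with a plane. We make this a coordinate plane by putting the point of $\pp^2$ on a
side of the triangle, and we use the three sides in turn.

If $3c\geq2r+3$ then $(2,3)$ is subabundant, and we split $(b,r)$ into blocks
$(2,3)$ and at most one block $(1,1)$. Otherwise $b=c$ and $3b-2r\in\{0,1,2\}$. In
the first case we split into blocks $(2,3)$. The second case is Strassen's
hypersurface (ii).

\case{The case $b=c=n$ even and $r=3n/2-1$.}
Here $n\geq72$ and $e=3n/2+1$. We split $(n,r)$ into two blocks with $k\leq n/2+1$
odd and $s=(3k-1)/2$. They have $ke-sm=(n+1-k)/2\geq2$. We apply Proposition
\ref{model} with clusters of size one. As $\beta_i$ varies, the $i$-th equation runs
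through a subspace $N_i$ of $\Hom(\cG,\cV)^*$.

A map $\varphi$ killed by all $N_i$ factors through the saturation $\cS$ of the
image of $\Hom(\cE,\cV)\otimes\cE=\cE^{\oplus2}$. This bundle has rank at most $4$
and slopes between $3/2$ and $3/2+1/n$, so it is semistable of slope $3/2$. Hence
$\dim\Hom(\cG,\cS)\leq2$, and $\dim\sum N_i\geq s$. The dimension of a partial sum
of the $N_i$ is submodular, and by symmetry it depends only on the number of
summands. So any $l$ of them span dimension at least $l$. By Rado's Theorem
\cite{Rad}, general elements of the $N_i$ are linearly independent.
\end{proof}

\section{The Main Estimate}

We now let $a\geq4$ and $u\geq2$. For a normalized block and clusters as in
Proposition \ref{model}, we put
$$ \gamma=s-k,\qquad q=\min(e/m,\,s/k),\qquad n=m-u-t, $$
$$ F=(q-1)m-u(t-1),\qquad G=\gamma-F,\qquad \omega=uk/\gamma-1 . $$
To a cluster of size $j$ we attach the three numbers
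$$ \lambda=(k-j)u-\gamma,\qquad \tau=(n\gamma-kF)/\lambda,\qquad H=G+(j+n-k)u. $$

\begin{thm}\label{estimate}
Suppose that Lemma \ref{schur} (c) applies to each cluster, that $F>0$, and that
each cluster satisfies $j\leq\gamma\leq u\lambda$. If $G>0$, suppose in addition that
each cluster satisfies
\begin{equation}\label{hyp}
j\leq 2F,\qquad 4j\leq3\gamma,\qquad H\geq\tau,
\end{equation}
and either $\tau u\geq G$ or
\begin{equation}\label{alt}
\gamma\geq k,\qquad H\geq\omega j,\qquad (u-\omega)H\geq\omega G\lambda/\gamma .
\end{equation}
Then the block $(k,s)$ is good.
\end{thm}

We first reformulate \eqref{bound}. Let $\cV_1$ be the kernel of
$\cV\to\bigoplus L(-p_i)$. It has rank $n$. The pair $(\cV_1,\cG)$ is general, even
when one point $p_i$ is fixed, and the extension classes
$\epsilon_i\in\Ext^1(L(-p_i),\cV_1)$ are general. Put
$$ \Lambda_i\ =\ \Hom\bigl({\rm coker}\,\iota_i,\ L(-p_i)\bigr),\qquad
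M=\textstyle\sum\lambda_i,\qquad \ell=\chi(\cV_1,\cG). $$
Then $\dim\Lambda_i=\lambda_i$, and one computes $M-\ell=ke-sm$ and
$n\gamma-kF=\max(\ell,M)$. The space on the right of \eqref{bound} is an extension
of the kernel of the connecting map
\begin{equation}\label{connect}
\textstyle\bigoplus\Lambda_i\ \longrightarrow\ \Ext^1(\cG,\cV_1)\,=\,\Hom(\cV_1,\cG)^*
\end{equation}
by $\Hom(\cG,\cV_1)$. So the block is good if $\ell\leq0$, and also if $n>0$ and all
$\lambda_i$ are zero. For $\ell>0$ we need the following bound.

\begin{lem}\label{key}
Fix a cluster, and assume the hypotheses of Theorem \ref{estimate}. The non-zero maps
$\psi:\cV_1\to\cG$ with $\dim(\Lambda\circ\psi)=R$ form a set of dimension at most
$\tau R$.
\end{lem}

\noindent {\sl Proof of Theorem \ref{estimate}:}
A map $\psi$ annihilates the image of \eqref{connect} if and only if each
$\epsilon_i$ is orthogonal to $\Lambda_i\circ\psi$. This imposes $\sum R_i$ linear
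conditions on the $\epsilon_i$. If the set of $\psi$ with given $R_1,\dots,R_t$ has
dimension $\Delta\leq\ell$, then Lemma \ref{key} gives
$\sum R_i\geq\Delta M/\max(\ell,M)$. Hence $\Delta-\sum R_i\leq\max(0,\ell-M)$. So
\eqref{connect} has maximal rank for general $\epsilon_i$. \qed

\vskip .2cm
\noindent {\sl Proof of Lemma \ref{key}:}
Let $p$ be the point of the cluster. We twist all bundles by $\cO(-p)$, and we write
$L'=L(-2p)$, which has degree $u$. Now $\cG$ has degree $\gamma$, it contains $j$
general sections, and $\cG''=\cG/\cO^j$ is semistable of rank $k-j$. The degree of
$\cV_1$ is $e-m-u(t-1)\geq F$. Let the image $\cI$ of $\psi$ have rank $\rho$ and
degree $z$, and put $v=k-n$. By semistability and Lemma \ref{count}, we have
$\rho F/n\leq z\leq\rho\gamma/k$, and the dimension in question is at most
$$ D\quad=\quad(nz-\rho F)+(\rho\gamma-kz)\quad=\quad\rho G-vz . $$
Let $\delta=\lambda-R$. For $\delta=0$ the claim is $\ell\leq\tau\lambda$, so we
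assume $\delta>0$.

\case{Step 1: A filtration.}
The elements of $\Lambda$ which kill $\psi$ define a map $\cG\to L'^{\oplus\delta}$.
Its kernel $\cP$ contains $\cI$ and $\cO^j$. Let $\cP_+\supset\cI$ be the part of
$\cP$ with positive slopes, and $\cP_0=\cP_++\cO^j$. Then $\cP_0/\cP_+$ is a trivial
subbundle $\cO^i$ of $\cP/\cP_+$. Let the bundle $\cR=\cG/\cP_0$ have rank $h$ and
degree $d$, and put $x=\gamma-d$ and $\xi=d/u$.

The slopes of $\cR$ are at most $u$, and $\xi\leq\delta$. Since
$\dim\Hom(\cR,L')=\delta$, we can write $\delta=\delta_0+\delta_1$, where
$\delta_1=hu-d\geq0$ and $\cR$ contains $L'^{\oplus\delta_0}$. The space $H^0(\cP_0)$
has dimension $x+i$, which lies between $j$ and $\gamma$. Together with the
semistability of $\cG$ and $\cG''$, this gives
\begin{equation}\label{constraints}
z\leq x,\quad j-i\leq x,\quad i\leq\min(u,\omega)\,\xi,\quad
Y:=d(k-j)/\gamma-h\ \geq\ \delta_0\lambda/\gamma .
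\end{equation}
We also note that $uY=d\lambda/\gamma-\delta_1$.

We apply Lemma \ref{count} to the filtration of $\cG$ with pieces $\cI$,
$\cP_+/\cI$, $\cO^i$, $L'^{\oplus\delta_0}$ and $\cR/L'^{\oplus\delta_0}$. The
condition that $j$ general sections lie in $H^0(\cP_0)$ has codimension $j(d-i)$. We
find that the maps $\psi$ with these invariants form a set of dimension at most
$D-C$, where
$$ C=\rho d-(h+i)z-P,\qquad P=(k-j)d-h\gamma-\delta_0\delta-i(x+i-j). $$
From $\xi\leq\delta$ we obtain
\begin{equation}\label{boundP}
P\ \leq\ \xi R-\delta_1x/u-i(x+i-j).
\end{equation}
Put $\kappa=\min(1,\tau/\xi)$. Both $D$ and $D-C$ are upper bounds, so it suffices
to prove that
$$ \Phi(\rho,z)\quad=\quad\tau R-D+\kappa C\quad\geq\quad0 . $$
We regard $\Phi$ as an affine function of $\rho$ and $z$. Its coefficient of $\rho$
is $\kappa d-G$, and $\Phi(0,0)\geq0$ by \eqref{boundP}.

\case{Step 2: The case $\kappa d\geq G$.}
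Since $\rho\geq kz/\gamma$ and $0\leq z\leq x$, it is enough to evaluate
$$ \Phi(kx/\gamma,\,x)\ =\ (\tau u-\kappa d)\,Y-\delta_0(\tau-\kappa\delta)
+\kappa\bigl(jdx/\gamma-i(j-i)\bigr). $$
The last term is non-negative because $i\leq d$, $j-i\leq x$, and the harmonic mean
is monotone. The first two terms have non-negative sum because $Y\geq\delta_0/u$ and
$\tau u-\kappa d\geq\max(0,u(\tau-\kappa\delta))$. This step covers all blocks with
$G\leq0$.

\case{Step 3: The case $\xi\leq\tau$ and $d<G$.}
Here $\kappa=1$ and $\Phi$ decreases in $\rho$. We have
$\rho\leq\min(nz/F,\,n,\,k-h-i)$, and the coefficient of $z$ is $v-h-i$. So $\Phi$
is at least the minimum of its values at $(0,0)$, $(n,F)$ and $(k-h-i,x)$. The last
two values are both equal to
$$ \Phi_1\ =\ \xi H-\zeta\delta_1/u-\delta_0(\tau-\delta)-i(j-G+d-i),
\qquad\hbox{where }\ \zeta=\tau u-G. $$
By \eqref{constraints}, we have $i(j-G+d-i)\leq\xi\,\pi(\xi)$, where
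$$ \pi(\xi)\ =\ \max\bigl\{\theta(j-G+(u-\theta)\xi)\ :\ 0\leq\theta\leq\min(u,\omega)\bigr\}. $$
This function is convex and non-decreasing. We claim that
\begin{equation}\label{twobounds}
\pi(\xi)\leq ujF/\gamma\quad\hbox{and}\quad\pi(\xi)\leq H-\tau+\xi
\qquad\hbox{for }\ 0\leq\xi\leq\min(\tau,G/u).
\end{equation}
For the first bound take $\xi=G/u$. If $j\geq2G$ then $\pi\leq u(j-G)$, and we use
$j\leq\gamma$. Otherwise $\pi\leq uj^2/(4G)$, and $j\gamma\leq4FG$ because
$\min(F,G)\geq j/2$ and $\max(F,G)\geq\gamma/2$.

We check the second bound at the two endpoints. At $\xi=0$ it follows from
$H\geq\tau$ if $j\leq G$. If $j>G$ then we use
$$ H-u(j-G)\ =\ (u-\omega)G+u\tau\lambda/\gamma . $$
This is at least $\tau$ if $\omega\leq u$. If $\omega>u$ then \eqref{alt} fails, so
$G\leq\tau u$, and the expression is at least $\tau u^2(1-j/\gamma)\geq\tau$. For the
right endpoint we use the identity $\gamma H=ujF+\zeta\lambda$. If $\zeta\geq0$ then
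it gives $H-\tau+G/u\geq ujF/\gamma$. If $\zeta<0$ then
$\pi(\tau)\leq\omega j\leq H$ by \eqref{alt}. This proves \eqref{twobounds}.

Now $0\leq\delta_1\leq u(\xi-\delta_0)\lambda/\gamma$ by \eqref{constraints}. For
$\zeta\geq0$ we conclude that
$$ \Phi_1\ \geq\ \delta_0(H-\tau+\xi)+(\xi-\delta_0)\,ujF/\gamma-\xi\pi(\xi)\ \geq\ 0. $$
For $\zeta<0$ we have $\Phi_1\geq\xi(H-\tau+\xi)-\xi\pi(\xi)\geq0$.

\case{Step 4: The case $\xi>\tau$ and $\tau u<G$.}
Here \eqref{alt} holds. Inside $H^0(\cP_0)$, the space $H^0(\cI)$ meets $H^0(\cO^j)$
in dimension at least $z-(x+i-j)$. This is a lower bound for the rank of
$\cI\cap\cO^j$. That sheaf has degree $\leq0$, and the quotient of $\cI$ by it embeds
into $\cG''$. Hence
$$ \max\bigl(0,\,z-(x+i-j)\bigr)\ \leq\ \rho-z(k-j)/\gamma . $$
With \eqref{boundP} and $i\leq\omega\xi$, this gives
$$ \Phi/\tau\ \geq\ \rho u-z-D/\tau-\omega\bigl(\rho-z(k-j)/\gamma\bigr). $$
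The point $(\rho,z)$ lies in the cone spanned by $(k,\gamma)$ and $(n,F)$. At these
two vectors, the right hand side equals $(u-\omega)j$ and
$H-\omega(H+G\lambda/\gamma)/u$. Both are non-negative by \eqref{alt}. \qed

\begin{ex}
Let $(a,b,c)=(13,14,86)$ and $r=141$, so that $m=25$ and $e=41$. The block
$(86,141)$ is the sum of three blocks $(25,41)$ and one block $(11,18)$. For
$(25,41)$ we take $u=2$ and clusters of sizes $6,7,7,7,7,7$. Then $\gamma=16$,
$n=17$, $F=6$ and $G=10$. The two sizes have $(\lambda,\tau,H)=(22,\frac{61}{11},6)$
and $(20,\frac{61}{10},8)$, and Theorem \ref{estimate} applies. For $(11,18)$ we take
$u=2$ and six clusters of size $3$. We conclude that $\Sec^{141}(X)$ is a
hypersurface in $\pp^{15651}$. \qed
\end{ex}

\section{The Choice of Clusters}

It remains to choose $u$ and $t$ for each normalized block with $a\geq4$ and
$e>8m/5$. This section contains only elementary inequalities. Put $y=s/k$ and
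$g=y-1$. Normalization gives $y-1/k<q\leq y$ and $e<qm+1$. Moreover,
$$ e/m\,<\,q_0+1/m\,\leq\,a/2,\qquad\hbox{where }\ q_0=ab/(m+c). $$
In particular, $\gamma\leq\lceil k(a-2)/2\rceil$. For $a=4$ we get $e\leq2m-2$.
Since $ab\leq(m+2)^2/4$ and $c>15000/(ab)$, the assumption $e>8m/5$ forces
$m\geq25$, and we have the following bounds:

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$m$ & 25 & 26 & 27 & 28 & 29 & 30 & 31\\ \hline
$e\leq$ & 43 & 50 & 58 & 67 & 77 & 87 & 98\\ \hline
\end{tabular}
\end{center}

\noindent For $m\geq27$, the same estimates give
\begin{equation}\label{mq}
m\geq3.5q+19\ \hbox{ if } q\leq6 \hbox{ or } c>m,\qquad\quad m>8q-4\ \hbox{ if } c>m .
\end{equation}
If $c\leq m$ then $k=c\geq25$ and $b\geq20$.

We always use clusters of the sizes $j_-=\lfloor s/t\rfloor$ and
$j_+=\lceil s/t\rceil$. Let $t'=s-tj_-$, let $\lambda$ now refer to the size $j_-$,
and put
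$$ Z=(q-1)m-\gamma,\qquad V=Z/g,\qquad H_0=u(j_--u-1)+(u-g)V . $$
Then $V>m-k-m/\gamma$. We have $V\geq0$ if $k\leq m$, and $V\geq-1-1/\gamma$ for long
blocks. We shall verify the following conditions:
\begin{itemize}
\item[(N0)] $2\leq u\leq a-2$, \ $t\leq b-3$, \ and $(u+\frac12-y)m\geq u^2+\frac u2+1$.
\item[(N1)] Either $t=s$, or $\sum_{l\neq i}j_l(k-j_i-j_l)>(k-j_i)^2$ for all $i$.
\item[(N2)] $j_+\leq\gamma$ and $(u+1)\gamma\leq u^2(k-j_+)$.
\item[(N3)] $j_+\leq2F$ and $4j_+\leq3\gamma$.
\item[(N4)] $H_0-u\max(Z,0)/\gamma\geq t$.
\item[(N5)] $(u+Z)\lambda\geq u^2t'$, or \eqref{alt} holds for $j_-$ with $H_0$ in place of $H$.
\end{itemize}

These conditions suffice. Indeed, (N0) gives the hypotheses of Proposition
\ref{model}, while (N1) and (N2) give those of Lemma \ref{schur} and
$\gamma\leq u\lambda_i$. Since $G=u(t-1)-Z$, {\em conditions {\rm (N3)--(N5)} are
not needed if $u(t-1)\leq Z$.} With $\sigma=\gamma m-k(q-1)m\geq0$, a cluster of size
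$j_i$ has
$$ H=H_0+u(j_i-j_-)+u\sigma/\gamma\qquad\hbox{and}\qquad\tau=(M+\sigma)/\lambda_i. $$
We have $M/\lambda_i\leq t$ for the smaller size. For the larger size,
$M/\lambda_i=t+u(t-t')/\lambda_i$, which is at most $t+u+uZ/\gamma$. So (N4) gives
$H\geq\tau$. If $t'=0$, or if $t-t'\leq\lambda_i$ for all $i$, then $H_0\geq t$ is
enough. Finally, $\tau u\geq G$ always holds for the larger size, and it follows
from the first form of (N5) for the smaller size.

In each case below, the last part of (N0) follows at once from the stated lower
bound on $m$, and we do not mention it again. If $e\leq2m-2$ then we first split off
as many blocks $(1,2)$ from a superabundant block as possible. After this, $y>9/5$
implies $q>9/5$, and $y=2$ implies $e\geq2m-1$. In Cases 1 and 2, condition (N1)
follows from this remark: if $t\geq6$, and if $k'=k-j_i$ and $\gamma$ are at least
$3$ and within a factor of two of each other, then
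$\sum_{l\neq i}j_l^2\leq((k'+\gamma)^2+6)/5<k'\gamma$.

\case{Case 1: $y\leq9/5$.}
Here $e\geq41$, $(q-1)m>15$ and $g>4/7$. Take $u=2$. If $s\leq7$ then we take
$t=s$, and $u(t-1)\leq Z$. Otherwise $k\geq5$ and we take $t=6$. Condition (N2)
follows from $j_+\leq(s+5)/6$ for $k\geq9$, and by inspection for $k\leq8$. For (N3)
use $F>e-m-11$ and $s\leq e<\frac83(e-m)$. For (N5) use $\lambda\geq0.6k$ and
$Z\geq\max(0,15-0.8k)$.

Condition (N4) is clear if $j_-\geq6$, and $G>0$ forces $\gamma\geq6$ and $j_-\geq2$.
For $s\leq35$, normalization gives $Z>0.36(40-s)-0.25$. The left side of (N4) is at
least $2j_--6+(1.5-2/\gamma)Z$. For $j_-=2,3,4,5$ we have $\gamma\geq6,7,9,11$ and
$Z>8.03,\,5.87,\,3.71,\,1.55$, so it exceeds $6$.

\case{Case 2: $9/5<y<2$, or a long block with $y=2\pm1/k$.}
Here $k\geq6$ and $m\geq26$. If $a\geq5$ then we take $(u,t)=(3,6)$. Condition (N2)
holds since $11\gamma\leq15k-15$, and (N3) holds since $F>0.8m-15$. For $k\leq m$ we
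have $\lambda\geq k$ and $Z\geq\max(0,20-\gamma)$. This gives (N5). It also gives
(N4), whose left side is at least $24-3j_-$ if $j_-\leq5$. A long block has $k\geq28$,
$Z>-1.04$, $\lambda\geq k-1.5$ and $j_-\geq9$, which suffices as well.

If $a=4$ then $c<1.28b$, so $m\geq57$ and $Z\geq\max(0,45-\gamma)$. We take
$(u,t)=(2,8)$. Now (N2) follows from $\gamma<k$, (N3) from $F>0.8m-14$, and (N5) from
$\lambda\geq k/2$. For (N4), either $j_-\geq7$ or $Z\geq18$.

\vskip .2cm
From now on $y\geq2$, so $a\geq5$ and $m\geq27$. A block with $y=2$ splits into
blocks with $k=2,3$. We record when $t\leq b-3$. If $c>m$ then $q<b/4+0.24$ and
$b\geq15$, so it holds whenever $t\leq9$ or $t<3q+1$. If $c\leq m$ then
$q<b/3+0.27$, and $q<6.7$ for $b\leq22$, so it holds whenever $t\leq 9$ or $t<2.5q+1$.

\case{Case 3: $k\leq4$.}
For $k=2$ take $u=\gamma$ and $t=s$. Then $m\geq\max(27,4u)$ and all $\lambda_i$ are
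zero, so the block is good by \eqref{connect}.

For $k=3$ take $u=\lceil\gamma/2\rceil+1$ and $t=s$. By \eqref{mq} we have
$m\geq1.5\gamma+12+21/(\gamma-1)$, which gives $u(t-1)\leq Z$. The bound $u\leq a-2$
fails only for $a=\gamma=5$. There $m\geq52$, as in Case 6, and we take $(u,t)=(3,8)$.
In the twist used for Lemma \ref{key}, each $\Lambda_i$ is spanned by a surjection from the
stable bundle $\cG$ of rank $3$ and degree $5$ onto $L'$. Its kernel is semistable of
slope $1$, and $\cV_1$ has larger slope. So $R=\lambda$ for all $\psi\neq0$, and the
conclusion of Lemma \ref{key} holds.

For $k=4$ we may assume that $\gamma$ is odd, since otherwise the block splits in
half. For $\gamma=5$ take $(u,t)=(3,9)$; then $Z\geq23$, $F\geq4$, $t'=0$, and all
conditions hold. For $7\leq\gamma\leq2a-7$ take $u=(\gamma+3)/2$ and $t=u+3$. Five
clusters have size one, which gives (N1). By \eqref{mq} we have
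$m\geq\gamma+15+36/(\gamma-1)$, which gives $u(t-1)\leq Z$. For $\gamma=2a-5\geq7$, we have
$q>(a-1)/2$ and hence $m>a^2-5$. We take $u=a-2$ and $t=s$, and again $u(t-1)\leq Z$.

\vskip .2cm
In Cases 4 and 5 we assume that the proposed $u$ is at most $a-2$. In both cases
$t\geq7$, and each $j_l$ with $l\neq i$ lies between $\frac14(k-j_i)$ and
$\frac34(k-j_i)$. This gives (N1).

\case{Case 4: $5\leq k\leq m$ and $2<y\leq3$.}
Take $t=\lceil3y\rceil$ and $u=t-4\in\{3,4,5\}$. Then $u/3<g\leq(u+1)/3$ and
$m\geq u+24$. Condition (N2) follows from $j_+\leq\lceil k/3\rceil$, and (N3) from
$F>m(u-2/k)/3-u(u+3)$. Since $\lambda\geq(u-1)k/3+ut'/t$, condition (N5) holds if
$(u+Z)k$ is at least $70,\,98,\,134$, respectively.

For $k\geq u+22$ this is clear, and (N4) follows from $j_-\geq7,7,8$. For
$5\leq k\leq u+21$ we use
$$ V>m-k-\frac{3m}{uk},\qquad j_-\geq\frac{(t-1)(k-3)+1}{3t}, $$
with $m=u+24$. The resulting lower bounds in (N4) and (N5) are concave in $k$, and
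they suffice at both endpoints.

\case{Case 5: $k\geq5$ and $y>3$, or a long block with $y=3-1/k$.}
Take
$$ u=\lceil7g/4\rceil+1,\qquad J=\lfloor3k/7\rfloor,\qquad t=\lceil s/J\rceil . $$
Then $u\geq5$, $(4u-1)/7<y\leq(4u+3)/7$ and $u-g\geq(3u+4)/7$. All $\lambda_i$ are at
least $k-J\geq4k/7$. This gives (N2). If $t'>0$ then $t-t'<J$, so we can replace (N4)
by $H_0\geq t$.

First let $k\leq18$. Then $c>m$, $J\geq k/3$ and $j_-\geq J-1$. Condition (N3) holds
because $F>(q-1)m-3uq\geq3.5$, by $u<1.75q+0.6$ and \eqref{mq}. From \eqref{mq} we
also get $m\geq\max(29,2u+18,4u-1)$, and hence $V\geq7u/3+12-k$. Since
$t\leq4(u-g)$ and $u\leq\frac73(u-g)$, this gives $H_0\geq t$. For (N5) we may assume
$t'>0$, so that $\lambda\geq u+4k/7$. If $u\leq12$ then $(u+gV)(u+4k/7)\geq3u^2y$, as
one sees at $k=5$ and $k=18$. If $u\geq13$ then $V\geq4u-21$ and $Z\geq u^2$, so
$(u+Z)(u+\gamma/u)\geq u(G+Z)=u^2(t-1)$.

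Now let $k\geq19$. Then $J\geq0.39k$, and $J\geq0.4k$ if $k\geq24$. We claim that
\begin{equation}\label{claim}
H_0\geq\max(16.3,\ 1.5u+2),\qquad
m\geq2.57u+\begin{cases}10&\hbox{if } u\leq10,\\ 7.5&\hbox{if } u\geq11.\end{cases}
\end{equation}
Put $\theta=y/t>0.39(t-1)/t$. Since $j_-\geq\theta k-1+1/t$, we have
\begin{equation}\label{H0}
H_0\ \geq\ u\bigl(\theta(k+V)-u-2+1/t\bigr)+(u-g-u\theta)V,
\end{equation}
where $k+V>m(1-1/\gamma)$ and $u-g-u\theta\geq0$. For $k\leq m$ this leads to the
following table. Its last column assumes $m>8q-4$.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$u$ & 5 & 6 & 7 & 8 & 9 & 10 & $\geq11$\\ \hline
$m\geq$ & 31 & 32 & 33 & 35 & 37 & 39 & $4u-1$\\ \hline
$\theta\geq$ & 0.34 & 0.346 & 0.351 & 0.354 & 0.357 & 0.362 & 0.364\\ \hline
$H_0\geq$ & 16.8 & 17.4 & 17.1 & 18.1 & 18.8 & 20.1 & $2.4u$\\ \hline
\end{tabular}
\end{center}

\noindent A long block has $m\geq31,\,33,\,37,\,8y-5$ when $y$ is close to $3,4,5$ or a
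larger integer, and \eqref{H0} gives $H_0\geq\max(19,2u)$.

There remain the nearly cubical formats, with $u\geq11$ and $m\leq8q-4$. Here
$25\leq k=c\leq m$ and $q_0>y-0.04$, and the ratio $x=(k-2)/q_0$ lies between $2.4$ and
$8$. On this interval, $\sqrt{1+x}\geq1.34+0.206x$. So $4q_0(m+k)\leq(m+2)^2$ implies
$$ m\ \geq\ 2q_0-2+2q_0\sqrt{1+x}\ \geq\ 4.68\,q_0+0.412\,k-2.83 . $$
Hence $m\geq2.67u+6.6$ and $V\geq2.67u-0.588k-4.1$. Since $t\geq15$, we have
$j_-\geq0.36k-0.2$. The resulting bound on $H_0$ increases with $k$. At $k=25$ it equals
$u(7.8-u)+(3u+4)(2.67u-18.8)/7$, which is at least $1.5u+2$. This proves \eqref{claim}.

We have $t\leq1.5u+2\leq H_0$. The bound on $m$ in \eqref{claim} gives
$F>(y-1.053)m-uy/0.39\geq0.22(m+1)$, which is (N3). For (N5) we check \eqref{alt}. We
have $\omega<(3u+8)/(4u-8)$, and $\omega<1.55$ if $u=5$. So $H_0\geq\omega j_-$ follows
from \eqref{claim} if $j_-\leq u+4$, and from the definition of $H_0$ otherwise.
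Finally, for $k\leq m$,
$$ \frac{\omega}{u-\omega}\cdot G\cdot\frac{\lambda}{\gamma}\ \leq\
\frac{\omega}{u-\omega}\cdot\frac{uy}{0.39}\cdot\frac{u-g-u\theta+u/19}{g}. $$
With $\theta$ replaced by its bound in the table, the right side decreases in $y$. It is
less than $16.1$ for $u=6$, and less than $\max(13.1,u)$ for all other $u$. For a long
block, $u\neq6$ and the bound on $G$ grows by less than six percent. So \eqref{alt}
follows from \eqref{claim}.

\case{Case 6: $k\geq5$, and the number $u$ proposed above exceeds $a-2$.}
Since $\gamma\leq\lceil k(a-2)/2\rceil$, this happens only in the five columns below,
or for $(a,k,\gamma)=(11,5,23)$, where $m>100$. The bounds on $m$ come from
$b\leq c=ab/q_0-m$ and $abc>15000$.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$a$ & 5 & 6 & 7 & 8 & 9\\ \hline
$y>$ & $7/3$ & $8/3$ & $23/7$ & $27/7$ & $31/7$\\ \hline
$q>$ & 2.2 & 2.53 & 3.11 & 3.68 & 4.25\\ \hline
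$m\geq$ & 52 & 48 & 48 & 49 & 59\\ \hline
$t$ & 12 & 12 & 14 & 16 & 18\\ \hline
left side of (N4) $\geq$ & 12.2 & 15 & 17 & 19 & 33\\ \hline
\end{tabular}
\end{center}

\noindent Take $u=a-2$. For $k=5$ we take $t=s$. Then $m\geq5a+9$ and $\gamma\geq2a-3$
give $u(t-1)\leq Z$. For $k\geq6$ we take $t$ from the table. Then
$j_+\leq\lceil k/4\rceil\leq k/3$, which gives (N1) because $\gamma>k$. It also gives
(N2) for $a\geq6$; for $a=5$ use $j_+\leq\lceil(5k+1)/24\rceil$. Condition (N3) follows
from the bounds on $q$ and $m$. The last row of the table follows from \eqref{H0}, since
$u-g-u\theta\geq u/k$.

We have $\lambda\geq u(k-1)/4$ and $g>0.4u$, so (N5) holds if
$(1+0.4V)(k-1)\geq4t-4$. For $6\leq k\leq m-2$, the left side exceeds
$(k-1)(1+0.4(m-k))-0.3m$, which is enough because $m\geq3t$. If $k\geq m-1$ then
$k\geq4t-3$. This is clear for $a\leq6$, and for $a\geq7$ it follows from
$2m-1\leq ab/q_0$ and $q_0>y-2/47$.

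\vskip .2cm
\noindent {\sl Proof of Theorem \ref{main} and Corollary \ref{maincor}:}
The unbalanced formats were treated in Section 2, and the formats with $abc\leq15000$
in \cite{COV}. Proposition \ref{ternary} covers $a=3$. For $a\geq4$, each block in
Proposition \ref{reduce} is good, by Proposition \ref{local} or by one of the six
cases above. This proves the theorem, and part (b) of the corollary.

For $abc\leq15000$, part (a) is contained in \cite{COV}. For larger formats we use a
theorem of Massarenti and Mella \cite[Theorem 1.5]{MM}: if $X$ has a non-degenerate
Gauss map and $\Sec^{r+1}(X)$ has dimension $(r+1)(\dim X+1)-1$, then a general point
of $\Sec^r(X)$ has a unique decomposition. The Segre variety is smooth and not linear,
so its Gauss map is non-degenerate, and Theorem \ref{main} gives the dimension. \qed

\end{document}
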